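\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\newcommand{\ov}{\overline}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
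\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bM}{\mathbf M}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ai}{A_{\mathrm{inf}}}
\newcommand{\Bp}{B^{+}_{\mathrm{dR}}}
\newcommand{\OB}{\mathcal O\mathbb B}

\begin{document}
\title{Heights of motives in algebraic families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We extend Faltings' comparison of heights from abelian varieties to the
cohomology of arbitrary smooth projective families over a number field.
The Kato--Koshikawa height of a fibre agrees, up to a logarithmic error, with
the Weil height attached to the Griffiths line bundle, uniformly over all
algebraic points. We deduce that Kato's finiteness conjecture holds within
every algebraic family, with no hypothesis on the base, on the degenerations
or on the period map. In particular it holds for complete intersections and
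for surfaces of general type. We also show that the height of the motive of a
smooth hypersurface is comparable to its height in the GIT moduli space.
\end{abstract}

\section{Introduction}

The purpose of this article is to determine how the height of a motive varies
in an algebraic family, and to derive from this the Northcott property
predicted by Kato. We begin by recalling where the question comes from.

In \cite{Fa}, Faltings attached a height to each abelian variety over a number
field and proved two facts about it. The height varies little in an isogeny
class. It also agrees, up to a logarithmic error, with a Weil height on the
moduli space, so that there are finitely many abelian varieties of given
dimension and bounded height. These facts are the basis of his proofs of the
conjectures of Tate, Shafarevich and Mordell.

Kato \cite{Ka14} extended the definition to pure motives with integral
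coefficients. The height of $M$ is the arithmetic degree of the line
\begin{equation}\label{eq:line}
  L(M)=\bigotimes_{r}\bigl(\det \gr^{r}M_{\dR}\bigr)^{\otimes r},
\end{equation}
whose metrics come from Hodge theory and whose integral structure comes from
$p$-adic Hodge theory. He conjectured that, over a given number field, there
are finitely many motives with given weight and Hodge numbers, semistable
reduction and bounded height \cite[Conj.~4.2]{Ka14}. He developed the theory
further in \cite{Ka18}.

Koshikawa \cite{Kos} gave a variant of the integral structure, based on Kisin
modules, and this is the one that we use. He proved that the height takes
finitely many values in the isogeny class of a motive with semistable
reduction. Thus the first of Faltings' two facts holds for motives. Lin
\cite{Lin} has extended this result to isogenies over $\ov\QQ$, assuming the
adelic Mumford--Tate conjecture.

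Less is known about the second fact. Koshikawa proved the finiteness of
rational points of bounded height for non-isotrivial families over a curve
that satisfy certain assumptions, among them log smooth degeneration
\cite[Thm.~1.2]{Kos}. He also proved a variant over a smooth projective base.
The usual parameter spaces, such as those of smooth hypersurfaces, are neither
curves nor projective. Over function fields, Mordant \cite{Mo} has studied the
analogous problem for pencils of hypersurfaces.

The difficulty is that the integral structure of $L(M)$ is extracted from the
Galois representation of one motive at a time. It does not come with a line
bundle on a model of the base. One has to control it at all primes, over
fields of arbitrary ramification, and at points that are arbitrarily close to
the boundary.

Our central result (Theorem \ref{thm:lattices}) provides this control. Let
$X\to S$ be a smooth projective morphism over a number field, and let $M_{x}$
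be the cohomology of the fibre $X_{x}$ in a fixed degree. After stratifying
$S$ and passing to a finite cover, we may suppose that $S$ is smooth and that
the monodromy is unipotent along a normal crossings boundary. Choose integral
models $\cG^{r}$ of the canonical extensions of the Hodge bundles. We prove
that there is one integer $N\ge 1$ such that, for every algebraic point $x$,
the lattice in $\gr^{r}M_{x,\dR}$ given by $p$-adic Hodge theory lies between
$N\cG^{r}_{x}$ and $N^{-1}\cG^{r}_{x}$. It follows
(Theorem \ref{thm:heights}) that
\begin{equation}\label{eq:intro}
  h(M_{x})=h_{\cL}(x)+O(\log h_{A}(x)),\qquad x\in S(\ov\QQ),
\end{equation}
where $\cL$ is the Griffiths line bundle and $h_{A}\ge 2$ is an ample height.

The proof has two local parts. We enclose Koshikawa's lattice between two
lattices that depend only on a Breuil--Kisin--Fargues module. At a fixed prime
we bound both in terms of a truncated period matrix and its inverse. These
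matrices extend across the boundary, so they are bounded by compactness
(Theorem \ref{thm:fixed}). No integral model of the family is needed here. At
almost all primes we compute both lattices exactly, using
$\Ai$-cohomology (Theorem \ref{thm:exact}).

The first application is that Kato's conjecture holds for the fibres of any
family (Theorem \ref{thm:northcott}). The period map may have fibres of
positive dimension, so no Torelli theorem is required. Consequently the
conjecture holds for all complete intersections and for all surfaces of
general type (Corollary \ref{cor:classes}).

The second application concerns hypersurfaces of degree at least three, other
than cubic surfaces. For these, the height of the motive and the GIT height
bound each other linearly (Corollary \ref{cor:git}).

The third application combines our results with Koshikawa's theorem on
isogenies. If the period map contracts no curve, then only finitely many
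fibres over a given number field lie in one isogeny class. Hence the Tate and
semisimplicity conjectures imply the Shafarevich conjecture for such families
(Corollary \ref{cor:isogeny}).

Let us make the scope of these statements clear. Motives are regarded through
their realizations, and isomorphisms are isomorphisms of systems of
realizations. We do not compare Koshikawa's integral structure with the
original one of \cite{Ka14}. Nor do we prove Kato's conjecture in full, since
the motives with given Hodge numbers are not known to fit into finitely many
families.

Several of our tools are borrowed. The logarithmic Riemann--Hilbert
correspondence of Diao, Lan, Liu and Zhu \cite{DLLZ} was used by Pila, Shankar
and Tsimerman \cite{PST} to control $p$-adic norms on Hodge bundles of Shimura
varieties. Section \ref{sec:fixed} follows their idea. The argument of Section
\ref{sec:exact} adapts the proof of Mazur's theorem by Berthelot and Ogus
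\cite[\S 8]{BO} to the cohomology of \v{C}esnavi\v{c}ius and Koshikawa
\cite{CK}. For primes that are large with respect to the dimension, a similar
comparison, going back to Faltings, appears in \cite[\S 3]{Kos}.

\section{Integral structures and the height of a motive}
\label{sec:def}

This section sets up our conventions and recalls the definition of the height.
It also introduces the two auxiliary lattices with which we will work.

Let $Y$ be a smooth projective variety over a number field $K$ and let
$w\ge0$. We write $H^{w}(Y)$ for its system of realizations in degree $w$. It
consists of the integral Betti cohomologies for all complex embeddings of $K$
and the $\widehat\ZZ$-adic \'etale cohomology, all taken modulo torsion, the
filtered de Rham cohomology, and the comparison isomorphisms. We use the
$p$-adic comparison isomorphism of Scholze \cite{Scho}. It agrees with the one
used in \cite{Kos}, by \cite{CK} and \cite{Gi}. A morphism is a compatible
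family of morphisms between the realizations. A \emph{motive} is the image of
an idempotent endomorphism of $H^{w}(Y)\otimes\QQ$, with the lattices obtained
by intersection. An \emph{isogeny} is a morphism that becomes invertible after
tensoring with $\QQ$.

We now fix a prime $p$. Let $C$ be the completion of $\ov\QQ_{p}$ and let
$\theta\colon\Ai\to\OO_{C}$ be Fontaine's map. With the notation of
\cite{BMS}, put
\[
  \mu=[\varepsilon]-1,\qquad \nu=\varphi^{-1}(\mu),\qquad \xi=\mu/\nu .
\]
Then $\xi$ generates $\ker\theta$, and $\theta(\nu)=\zeta_{p}-1$ divides $p$
in $\OO_{C}$. Moreover
\begin{equation}\label{eq:sat}
  \Ai\cap\xi^{n}\Bp=\xi^{n}\Ai\qquad(n\ge0).
\end{equation}

Let $T$ be a Galois stable lattice in a de Rham representation of a $p$-adic
field. Let $V$ be the associated de Rham space, formed covariantly, and assume
that its filtration satisfies $F^{0}V=V$ and $F^{w+1}V=0$. The lattice
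$\Xi=V\otimes\Bp$ of $T\otimes B_{\dR}$ satisfies
\begin{equation}\label{eq:Xi}
  \xi^{w}(T\otimes\Bp)\subset\Xi\subset T\otimes\Bp,\qquad \Xi/\xi\Xi=V_{C}.
\end{equation}
The image of $\Xi\cap\xi^{r}(T\otimes\Bp)$ in $V_{C}$ is $F^{r}V_{C}$.

By a theorem of Fargues \cite[Thm.~4.28]{BMS}, finite free
Breuil--Kisin--Fargues modules are equivalent to pairs formed by a finite free
$\ZZ_{p}$-module and a $\Bp$-lattice in its extension to $B_{\dR}$. Let $\MM$
be the module that corresponds to $(T,\Xi)$. It is free over $\Ai$, and
\[
  \MM[1/\mu]=T\otimes\Ai[1/\mu],\qquad \MM\otimes_{\Ai}\Bp=\Xi,
\]
the first identification being compatible with Frobenius. Thus $\MM/\xi\MM$ is
a lattice in $V_{C}$. The two outer lattices in \eqref{eq:Xi} correspond to
$\mu^{w}(T\otimes\Ai)$ and $T\otimes\Ai$. Hence, by functoriality,
\begin{equation}\label{eq:mu}
  \mu^{w}(T\otimes\Ai)\subset\MM\subset T\otimes\Ai .
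\end{equation}

\begin{definition}
  Put $\Fil^{r}\MM=\MM\cap\xi^{r}(T\otimes\Bp)$. We denote by
  $\Lambda^{r}_{-}(T)$ the image of $\Fil^{r}\MM$ in $\gr^{r}V_{C}$, and by
  $\Lambda^{r}_{+}(T)$ the image of $(\MM/\xi\MM)\cap F^{r}V_{C}$ in
  $\gr^{r}V_{C}$.
\end{definition}

These modules are additive and functorial in $T$, and they do not change under
finite extension of the ground field.

Koshikawa's lattices are defined as follows \cite[\S 2.6]{Kos}. Extend the
ground field so that $T$ is semistable, and choose a uniformizer $\varpi$,
with Eisenstein polynomial $E$. Let $\mathfrak M$ be the Kisin module of $T$
over $\mathfrak S=W[[u]]$. (The functors of \cite{Kos} are contravariant, so
there it is attached to the dual of $T$.) The quotient
$\varphi^{*}\mathfrak M/E$ is a lattice in $V$. It is filtered by the images
of the filtration steps of the Breuil module of $\mathfrak M$. Let
$\Lambda^{r}(T)$ be the image of the $r$-th step in $\gr^{r}V$. This lattice
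is independent of the choices and commutes with finite extensions.

\begin{lemma}\label{lem:sandwich}
  We have
  $\Lambda^{r}_{-}(T)\subset\Lambda^{r}(T)\otimes\OO_{C}\subset\Lambda^{r}_{+}(T)$.
\end{lemma}
\begin{proof}
  Map $\mathfrak S$ to $\Ai$ by $u\mapsto[\varpi^{\flat}]$. The comparison map
  of Kisin and Liu identifies $\Ai\otimes\varphi^{*}\mathfrak M$ with $\MM$;
  see \cite[\S 2.5]{Kos} and \cite[\S 4.4]{BMS}. The resulting embedding of
  $V\otimes\Bp$ differs from the de Rham comparison by the exponential of
  $\pm\log([\varpi^{\flat}]/\varpi)$ times the monodromy operator. This is the
  identity modulo $\xi$, so $\MM/\xi\MM$ is the extension of scalars of
  $\varphi^{*}\mathfrak M/E$ inside $V_{C}$. The second inclusion follows.

  The same identification gives $\Ai\otimes\mathfrak M=\varphi^{-1}(\MM)$.
  This module spans $T\otimes\Bp$, because $\nu$ is a unit of $\Bp$. By
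  \eqref{eq:sat} and the flatness of $\Ai$ over $\mathfrak S$,
  \[
    \Fil^{r}\MM=\MM\cap\xi^{r}\varphi^{-1}(\MM)
    =\Ai\otimes(\varphi^{*}\mathfrak M\cap E^{r}\mathfrak M).
  \]
  The $r$-th step of the Breuil module contains
  $\varphi^{*}\mathfrak M\cap E^{r}\mathfrak M$ \cite[\S 2.4]{Kos}. This gives
  the first inclusion.
\end{proof}

Let $M$ be a motive of weight $w$ over $K$. Extend $K$ so that each $p$-adic
realization is semistable at the places above $p$. The lattices $\Lambda^{r}$
then give an integral structure to the line \eqref{eq:line}. At a complex
embedding, the Hodge decomposition identifies $L(M)\otimes\ov{L(M)}$ with the
$w$-th power of the determinant of the Betti realization. If $s\otimes\ov s$
is $z$ times an integral generator, one puts $\|s\|=|z|^{1/2}$
\cite[\S 1]{Ka14}.

\begin{definition}
  The (stable) \emph{height} of $M$ is
  $h(M)=\widehat{\deg}\,L(M)/[K:\QQ]$.
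\end{definition}

\begin{remark}
  We will use $\Lambda^{r}$ only through Lemma \ref{lem:sandwich}. Hence our
  estimates hold for every integral structure on $L(M)$ lying between those
  defined by $\Lambda_{-}$ and by $\Lambda_{+}$. An example is the tensor
  product of the determinants of the filtration steps of
  $\varphi^{*}\mathfrak M/E$ of positive index. Rescaling the metrics by
  powers of $2\pi$ does not affect the estimates either.
\end{remark}

\section{De Rham lattices in a $p$-adic family}
\label{sec:fixed}

Here we show that, for a fixed prime, the lattices $\Lambda^{r}_{\pm}$ stay at
bounded distance from those of an integral model. We start with an estimate
for a single representation, keeping the notation of Section \ref{sec:def}. A
basis $(e_{i})$ of a filtered space is \emph{adapted}, with weights $(r_{i})$,
if each $F^{r}$ is spanned by the $e_{i}$ with $r_{i}\ge r$.

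\begin{lemma}\label{lem:matrix}
  Let $(e_{i})$ be an adapted basis of $V_{C}$ with weights $(r_{i})$, and let
  $L$ be its $\OO_{C}$-span. Let $m_{i}\in\Xi$ be lifts of the $e_{i}$ such
  that the $\xi^{-r_{i}}m_{i}$ form a basis of $T\otimes\Bp$. Let $g$ be the
  matrix of this basis with respect to a basis of $T$. Assume that the entries
  of $p^{c}g$ and $p^{c}g^{-1}$ belong to $\Ai+\xi^{w+1}\Bp$. Then, for all
  $r$,
  \[
    p^{c+w}\gr^{r}L\subset\Lambda^{r}_{-}(T)\subset\Lambda^{r}_{+}(T)
    \subset p^{-c}\gr^{r}L .
  \]
\end{lemma}
\begin{proof}
  Put $P=(T\otimes\Ai)\cap\Xi$. We claim that
  \begin{equation}\label{eq:P}
    \nu^{w}P\subset\MM\subset P.
  \end{equation}
  The second inclusion follows from \eqref{eq:mu}. If $y\in P$, then
  $\xi^{w}\nu^{w}y\in\MM$, again by \eqref{eq:mu}. So $\nu^{w}y$ belongs to
  $\xi^{-w}\MM\cap(\MM\otimes\Bp)$, which is $\MM$ by \eqref{eq:sat}. This
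  proves the claim.

  By the hypothesis on $g$, there are $a_{i}\in T\otimes\Ai$ with
  \[
    \xi^{r_{i}}a_{i}-p^{c}m_{i}\in\xi^{w+1}(T\otimes\Bp)\subset\xi\Xi .
  \]
  Thus $\xi^{r_{i}}a_{i}\in P$, and
  $\nu^{w}\xi^{r_{i}}a_{i}\in\Fil^{r_{i}}\MM$ by \eqref{eq:P}. The image of
  this element in $V_{C}$ is $\theta(\nu)^{w}p^{c}e_{i}$. As $\theta(\nu)$
  divides $p$, we obtain the first inclusion.

  Now let $y\in\MM$ and write $y=\sum b_{i}\xi^{-r_{i}}m_{i}$. Since
  $y\in T\otimes\Ai$, the hypothesis on $g^{-1}$ provides $b_{i}'\in\Ai$ with
  $p^{c}b_{i}\equiv b_{i}'$ modulo $\xi^{w+1}$. The $m_{i}$ form a basis of
  $\Xi$ and $y\in\Xi$, so $b_{i}\in\xi^{r_{i}}\Bp$. Since $r_{i}\le w$,
  equation \eqref{eq:sat} gives $b_{i}'\in\xi^{r_{i}}\Ai$, and
  \[
    \theta(p^{c}b_{i}\xi^{-r_{i}})=\theta(b_{i}'\xi^{-r_{i}})\in\OO_{C}.
  \]
  Hence $\MM/\xi\MM\subset p^{-c}L$, which implies the last inclusion.
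\end{proof}

Let $\ov S$ be a smooth projective variety over a $p$-adic field $K$, let $D$
be a simple normal crossings divisor, and put $S=\ov S\setminus D$. Let $\TT$
be a de Rham local system of free $\ZZ_{p}$-modules on $S$. We assume that the
jumps of its Hodge filtration lie in $[0,w]$ and that its geometric monodromy
along $D$ is unipotent. We write $\OB^{+}\subset\OB$ for the logarithmic de
Rham period sheaves on the pro-Kummer \'etale site of $\ov S^{\mathrm{an}}$.
We need the following results of Diao, Lan, Liu and Zhu
\cite[Thms.~1.1, 3.2.7, 3.2.12 and \S\S 2.3, 2.4, 3.4]{DLLZ}; see also
\cite[\S 2.2]{RC}.

\begin{enumerate}[(a)]
\item The system $\TT$ extends to the Kummer \'etale site. There is a vector
  bundle $\cE$ on $\ov S$, with a logarithmic connection $\nabla$ with
  nilpotent residues and a filtration by subbundles satisfying Griffiths
  transversality, and a horizontal filtered isomorphism
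  \begin{equation}\label{eq:RH}
    \cE\otimes\OB\cong\TT\otimes\OB .
  \end{equation}
  Its pull-back to a classical point $x$ of $S$ is the de Rham comparison
  isomorphism of $\TT_{x}$.
\item If $\TT$ is $R^{w}f_{*}\ZZ_{p}$ modulo torsion, with $f$ smooth and
  projective, then $\cE|_{S}$ is the filtered Gauss--Manin connection. Thus
  $\cE$ is its canonical extension.
\item Let $U$ be an affinoid with \'etale coordinates $z_{1},\dots,z_{n}$, each
  of which is a unit or an equation of a component of $D$, and whose product
  defines $D$. There is a log affinoid perfectoid cover $\widetilde U$ of $U$
  over $C$, which is a tower of finite covers and trivializes $\TT$. On it
  \[
    \OB^{+}=\mathbb B^{+}_{\dR}[[y_{1},\dots,y_{n}]],\qquad
    y_{j}\in\Fil^{1},\qquad \nabla y_{j}=-dz_{j}/z_{j}.
  \]
  The horizontal sections of $\Fil^{0}\OB$ are those of $\mathbb B^{+}_{\dR}$.
\end{enumerate}

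Choose a projective model of $\ov S$ over $\OO_{K}$ on which each $\gr^{r}\cE$
extends to a vector bundle $\cG^{r}$. Every $x\in S(\ov K)$ then determines an
$\OO_{C}$-lattice $\cG^{r}_{x}$ in $\gr^{r}\cE_{x}\otimes C$.

\begin{theorem}\label{thm:fixed}
  There is an integer $c$ such that, for all $x\in S(\ov K)$ and all $r$,
  \[
    p^{c}\cG^{r}_{x}\subset\Lambda^{r}_{-}(\TT_{x})\subset
    \Lambda^{r}_{+}(\TT_{x})\subset p^{-c}\cG^{r}_{x}.
  \]
\end{theorem}
\begin{proof}
  Cover $\ov S^{\mathrm{an}}$ by finitely many affinoids $U$ as in (c), on
  each of which $\cE$ has an adapted basis $(e_{i})$, with weights $(r_{i})$.
  Since $U$ is quasi-compact, the lattices $\cG^{r}_{x}$ and those spanned by
  the $e_{i}(x)$ differ by a bounded power of $p$. Therefore it suffices to
  verify the hypothesis of Lemma \ref{lem:matrix} at the points of
  $U\setminus D$, with a constant that does not depend on the point.

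  Write $\nabla_{j}=\nabla(z_{j}\partial/\partial z_{j})$. Using multi-index
  notation, define sections of $\cE\otimes\OB^{+}$ over $\widetilde U$ by
  \[
    m_{i}=\sum_{\alpha\in\mathbb N^{n}}\nabla^{\alpha}(e_{i})\otimes
    \frac{y^{\alpha}}{\alpha!}.
  \]
  They are horizontal. By Griffiths transversality, the coefficient of $e_{j}$
  in $m_{i}-e_{i}$ belongs to $\Fil^{\max(1,\,r_{i}-r_{j})}$. So the matrix
  that expresses the $\xi^{-r_{i}}m_{i}$ in terms of the $\xi^{-r_{j}}e_{j}$
  has entries in $\Fil^{0}\OB$, and it is triangular unipotent modulo
  $\Fil^{1}$. As the filtration is complete, the $\xi^{-r_{i}}m_{i}$ form a
  basis of $\Fil^{0}(\cE\otimes\OB)$.

  Let $g$ be the matrix of this basis with respect to a basis of
  $\TT(\widetilde U)$, by means of \eqref{eq:RH}. The entries of $g$ and of
  $g^{-1}$ are horizontal sections of $\Fil^{0}\OB$. Hence they belong to
  $\mathbb B^{+}_{\dR}(\widetilde U)$. If $(R,R^{+})$ is the perfectoid pair
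  of $\widetilde U$, then
  \[
    \mathbb B^{+}_{\dR}(\widetilde U)/\xi^{w+1}
    =\bigl(\Ai(R^{+})/\xi^{w+1}\bigr)[1/p].
  \]
  Thus, for some $c$, the entries of $p^{c}g$ and $p^{c}g^{-1}$ belong to
  $\Ai(R^{+})+\xi^{w+1}\mathbb B^{+}_{\dR}(\widetilde U)$.

  Let $x$ be a $\ov K$-point of $U\setminus D$, and lift it to a $C$-point of
  $\widetilde U$. Evaluation at this point sends $\Ai(R^{+})$ to $\Ai$,
  $\OB^{+}$ to $\Bp$, and each $y_{j}$ into $\xi\Bp$. It therefore sends
  $m_{i}$ to an element of $\cE_{x}\otimes\Bp=\Xi$ that lifts $e_{i}(x)$.
  These elements satisfy the hypothesis of Lemma \ref{lem:matrix} with the
  constant $c$.
\end{proof}

\section{De Rham lattices of semistable models}
\label{sec:exact}

The constant in Theorem \ref{thm:fixed} depends on $p$. In order to sum over
all places, we need to know that it can be taken to be zero for almost all
$p$. This will follow from the result of this section.

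Let $\cY$ be a projective semistable scheme over the ring of integers of a
$p$-adic field $K$. Let $\mathfrak Y$ be the $p$-adic completion of
$\cY_{\OO_{C}}$, and let $\Omega^{a}$ denote the sheaves of relative
logarithmic forms. Write $T$ for $H^{w}(\cY_{\ov K},\ZZ_{p})$ modulo torsion.

\begin{theorem}\label{thm:exact}
  Assume that all the modules $H^{b}(\cY,\Omega^{a})$ are free. Then, for all
  $r$,
  \[
    \Lambda^{r}_{-}(T)=\Lambda^{r}_{+}(T)=H^{w-r}(\cY,\Omega^{r})\otimes\OO_{C}.
  \]
\end{theorem}

Before giving the proof, we recall what we need from \cite{CK}. On the \'etale
site of $\mathfrak Y$ there is a complex $A\Omega$, obtained by applying
$L\eta_{\mu}$ to the direct image of $\mathbb A_{\mathrm{inf}}$ from the
generic fibre. Let $\cK$ be the complex obtained by applying $L\eta_{\nu}$
instead. Then $A\Omega=L\eta_{\xi}\cK$, and $\varphi$ induces a semilinear
isomorphism $\cK\cong A\Omega$. The Frobenius of $A\Omega$ is the composition
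$L\eta_{\xi}\cK\to\cK\cong A\Omega$.

\begin{enumerate}[(a)]
\item The cohomology sheaves of $\cK/\xi$ are isomorphic to the $\Omega^{a}$.
  With the Bockstein differential they form the logarithmic de Rham complex,
  and this identifies $A\Omega/\xi$ with $\Omega^{\bullet}$
  \cite[Thms.~4.2, 4.11, 4.17]{CK}.
\item If the logarithmic de Rham cohomology of $\cY$ is free in all degrees,
  then so is the cohomology of $A\Omega$. In this case $H^{w}(A\Omega)=\MM$,
  and $\MM/\xi\MM$ is the logarithmic de Rham lattice in $V_{C}$
  \cite[\S 7 and Thm.~8.7]{CK}.
\end{enumerate}

We represent $\cK$ by a complex without $\xi$-torsion. Then $A\Omega$ is
represented by the subcomplex of $\cK[1/\xi]$ with terms
\[
  (\eta\cK)^{i}=\{x\in\xi^{i}\cK^{i}\mid dx\in\xi^{i+1}\cK^{i+1}\}.
\]
The quasi-isomorphism $\eta\cK/\xi\to\Omega^{\bullet}$ sends a section $x$ of
degree $i$ to the class of $\xi^{-i}x$. For $r\in\ZZ$, put
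$\cN^{r}=\eta\cK\cap\xi^{r}\cK$. The next lemma is standard; compare
\cite[\S 8]{BO} and \cite[Prop.~5.8]{BMS2}.

\begin{lemma}\label{lem:nygaard}
  Division by $\xi^{r}$ identifies $\cN^{r}/\cN^{r+1}$ with
  $\tau^{\le r}(\cK/\xi)$. The natural map
  $\cN^{r}/\xi\cN^{r-1}\to\Omega^{\ge r}$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
  The term of degree $i$ of $\cN^{r}$ is $\xi^{r}\cK^{i}$ if $i<r$, and
  $(\eta\cK)^{i}$ if $i\ge r$. This gives the first assertion. It also shows
  that the second map is surjective and that its source vanishes in degrees
  below $r-1$. We check that its kernel is acyclic.

  In degree $i\ge r-1$, a local section of the kernel is represented by
  $x=\xi^{i+1}a+\xi^{i}db$, with $b=0$ if $i=r-1$. If it is a cycle, then
  $dx\in\xi^{i+2}\cK^{i+1}$, so $da\in\xi\cK^{i+1}$. Then $\xi^{i}a$ is a
  section of $\cN^{r-1}$, and $x\equiv d(\xi^{i}b)$ modulo $\xi\cN^{r-1}$.
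  Finally, $\xi^{i}b$ represents a section of the kernel in degree $i-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
  The Hodge spectral sequence of $\cY$ degenerates after inverting $p$, and
  its initial terms are free. Hence it degenerates, and the logarithmic de
  Rham cohomology is free, with free graded pieces. By (b), this gives the
  formula for $\Lambda^{r}_{+}(T)$.

  By (b) again, $H^{n}(\cK)$ is free, and its rank is the $n$-th Betti number.
  The spectral sequence $H^{b}(\Omega^{a})\Rightarrow H^{a+b}(\cK/\xi)$
  therefore degenerates after inverting $p$, for reasons of rank. Its initial
  terms being free, it degenerates. In particular, all the maps
  \begin{equation}\label{eq:inj1}
    H^{n}(\tau^{\le r}(\cK/\xi))\longrightarrow H^{n}(\cK/\xi)
  \end{equation}
  are injective.

  We claim that all the maps
  \begin{equation}\label{eq:inj2}
    H^{n}(\cN^{r})\longrightarrow H^{n}(\xi^{r}\cK)
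  \end{equation}
  are injective as well. This is clear for $r>n$, because $\xi^{r}\cK/\cN^{r}$
  is concentrated in degrees at least $r$. We continue by descending induction
  on $r$. Let $z$ be in the kernel of \eqref{eq:inj2}. By Lemma
  \ref{lem:nygaard} and \eqref{eq:inj1}, it comes from some
  $z'\in H^{n}(\cN^{r+1})$. The map
  $H^{n}(\xi^{r+1}\cK)\to H^{n}(\xi^{r}\cK)$ is injective, since $H^{n}(\cK)$
  is free. So $z'$ maps to zero in $H^{n}(\xi^{r+1}\cK)$, and $z'=0$ by
  induction.

  The claim implies that multiplication by $\xi$ is injective from
  $H^{w+1}(\cN^{r-1})$ to $H^{w+1}(\cN^{r})$. By Lemma \ref{lem:nygaard}, the
  map
  \begin{equation}\label{eq:onto}
    H^{w}(\cN^{r})\longrightarrow H^{w}(\Omega^{\ge r})
  \end{equation}
  is then surjective. If $y\in\MM$ comes from $H^{w}(\cN^{r})$, the
  description of the Frobenius shows that $\varphi(y)\in\varphi(\xi)^{r}\MM$.
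  By \eqref{eq:mu} we get $y\in\xi^{r}(T\otimes\Ai)$, so $y\in\Fil^{r}\MM$.
  Together with \eqref{eq:onto}, this shows that $\Lambda^{r}_{-}(T)$ contains
  $H^{w-r}(\cY,\Omega^{r})\otimes\OO_{C}$.
\end{proof}

\begin{corollary}\label{cor:logsmooth}
  Theorem \ref{thm:exact} remains true if $\cY$ is projective, log smooth and
  saturated over $\OO_{K}$, with a Zariski log structure that is trivial on
  the generic fibre.
\end{corollary}
\begin{proof}
  After a finite extension of $K$, there is a log blow-up
  $\beta\colon\cY'\to\cY$ with $\cY'$ semistable \cite{KKMS}, \cite{Sa}. It is
  an isomorphism on generic fibres. We have $\beta^{*}\Omega^{a}=\Omega^{a}$,
  because $\beta$ is log \'etale, and $R\beta_{*}\OO_{\cY'}=\OO_{\cY}$ by
  \cite[Thm.~11.3]{Ka94}. Thus $\cY$ and $\cY'$ have the same logarithmic
  Hodge cohomology, and we apply the theorem to $\cY'$.
\end{proof}

\section{Comparison with the Griffiths line bundle}
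\label{sec:global}

We now combine the two local results. From here on $k$ is a number field, which
we may replace by a finite extension whenever convenient.

\begin{definition}
  Let $S$ be a reduced quasi-projective $k$-scheme. A \emph{family of motives}
  $\bM$ over $S$ consists of a smooth projective morphism $f\colon X\to S$, an
  integer $w\ge0$, and an idempotent $e$ of the relative cohomology of $f$ in
  degree $w$. By this we mean idempotent endomorphisms of the rational Betti,
  \'etale and filtered de Rham realizations, which correspond under the
  comparison isomorphisms at every closed point. The motive that $e$ cuts out
  of $H^{w}(X_{x})$ is denoted by $M_{x}$.
\end{definition}

The main example is $e=1$. We call $\bM$ \emph{unipotent} if $S$ is smooth and
the local monodromies of $\bM$ are unipotent along the boundary of a smooth
projective compactification $\ov S$ with simple normal crossings boundary $D$.
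In this case the de Rham realization has a canonical extension $\cE$ to
$\ov S$, characterized by the nilpotence of its residues. The Hodge filtration
extends to a filtration of $\cE$ by subbundles \cite{Sch}. The \emph{Griffiths
line bundle} is
\[
  \cL=\bigotimes_{r}(\det\gr^{r}\cE)^{\otimes r}.
\]

Choose a projective model of $\ov S$ over $\OO_{k}$ on which each $\gr^{r}\cE$
extends to a vector bundle $\cG^{r}$. A point $x\in S(\ov k)$ and an embedding
$\iota\colon\ov k\to\ov\QQ_{p}$ determine three submodules
$\cG^{r}_{x,\iota}$, $\Lambda^{r}_{-}(M_{x},\iota)$ and
$\Lambda^{r}_{+}(M_{x},\iota)$ of $\gr^{r}M_{x,\dR}\otimes C$.

A homomorphism of vector bundles on $\ov S$, multiplied by a suitable positive
integer, respects the lattices given by any chosen models. Moreover, the
filtered canonical extension is functorial and commutes with pull-back. Hence,
up to multiplication by integers that do not depend on $(x,\iota)$, the
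lattices $\cG^{r}_{x,\iota}$ are independent of the compactification and the
model, functorial in $\bM$, and compatible with pull-back by morphisms of
smooth varieties.

\begin{theorem}\label{thm:lattices}
  Let $\bM$ be a unipotent family of motives over $S$. There is an integer
  $N\ge1$ such that
  \begin{equation}\label{eq:main}
    N\cG^{r}_{x,\iota}\subset\Lambda^{r}_{-}(M_{x},\iota)\subset
    \Lambda^{r}_{+}(M_{x},\iota)\subset N^{-1}\cG^{r}_{x,\iota}
  \end{equation}
  for all $x\in S(\ov k)$, all primes $p$, all embeddings $\iota$ and all $r$.
\end{theorem}
\begin{proof}
  We first treat semistable families. Let $g\colon\ov Y\to\ov S$ be a morphism
  of smooth projective varieties such that $g^{-1}(D)$ is a simple normal
  crossings divisor. Suppose that, \'etale locally, $g$ is given by
  \begin{equation}\label{eq:ss}
    z_{j}=\prod_{i\in I_{j}}t_{i},
  \end{equation}
  where the $I_{j}$ are disjoint and non-empty, and $I_{j}$ has one element
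  unless $z_{j}$ defines a component of $D$. Let $\bM$ be the whole cohomology
  of degree $w$ of $g$ over $S$.

  The logarithmic Hodge sheaves $R^{b}g_{*}\Omega^{a}$ are locally free and
  the Hodge spectral sequence degenerates \cite[Cor.~7.2]{IKN}. The residues
  of the Gauss--Manin connection are nilpotent, since the fibres are reduced.
  Thus $\bM$ is unipotent and $\gr^{r}\cE=R^{w-r}g_{*}\Omega^{r}$. We spread
  out $g$, its charts \eqref{eq:ss} and this identification over
  $\OO_{k}[1/N_{0}]$. For a suitable $N_{0}$, all the Hodge sheaves remain
  locally free. They then commute with arbitrary base change.

  Let $p\nmid N_{0}$. A pair $(x,\iota)$ gives a point of the model of $\ov S$
  with values in the ring of integers of a $p$-adic field. Its generic point
  is not in $D$. The fibre over this point is log smooth and saturated, with
  trivial log structure on its generic fibre and with free logarithmic Hodge
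  cohomology. By Corollary \ref{cor:logsmooth},
  \[
    \Lambda^{r}_{-}(M_{x},\iota)=\Lambda^{r}_{+}(M_{x},\iota)=\cG^{r}_{x,\iota}.
  \]
  At each of the finitely many places of $k$ that divide $N_{0}$ we apply
  Theorem \ref{thm:fixed}. This proves \eqref{eq:main} for semistable
  families.

  Next, the validity of the theorem is preserved by pull-back and by direct
  sums. It is also preserved by retracts up to isogeny. Indeed, let
  $a\colon\bM\to\bM'$ and $b\colon\bM'\to\bM$ satisfy $ba=m$, a positive
  integer. Assume that \eqref{eq:main} holds for $\bM'$ with the integer $N'$.
  Choose $n$ such that $na$ and $nb$ respect the lattices of the models. Then,
  omitting indices,
  \[
    mnN'\cG\subset b(N'\cG')\subset b(\Lambda'_{-})\subset\Lambda_{-},\qquad
    mnN'\Lambda_{+}\subset nb(N'\Lambda'_{+})\subset nb(\cG')\subset\cG .
  \]

  We come to the general case. By noetherian induction, it is enough to find,
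  for each irreducible closed subvariety $Z$ of $S_{\ov k}$, a smooth variety
  $U$ and a dominant morphism $U\to Z$ such that the theorem holds for the
  pull-back of $\bM$ to $U$. After a finite \'etale base change, $X|_{Z}$ is a
  disjoint union of families with geometrically connected fibres. By the
  preceding paragraph, we may assume that there is only one such family and
  that $e=1$, provided that the pull-back we construct is unipotent.

  Compactify $X|_{Z}\to Z$. By the semistable reduction theorem of Abramovich
  and Karu \cite{AK}, as completed by Adiprasito, Liu and Temkin \cite{ALT},
  a projective alteration of the base followed by a projective modification of
  the total space yields a semistable family in the above sense. Over a dense
  open subset $U$ of its base, we obtain a morphism $\beta\colon Y\to X_{U}$
  of smooth projective families that is birational on every fibre. The theorem
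  holds for the cohomology of $Y$ over $U$. The map $\beta_{*}$ is adjoint to
  $\beta^{*}$ for the cup product, so it is a morphism of realizations, and
  $\beta_{*}\beta^{*}=1$. Hence the cohomology of $X_{U}$ is a retract of that
  of $Y$. It is therefore unipotent and satisfies the theorem.
\end{proof}

Let $h_{\cL}$ be a Weil height attached to $\cL$, and let $h_{A}\ge2$ be a
Weil height attached to an ample line bundle on $\ov S$.

\begin{theorem}\label{thm:heights}
  Let $\bM$ be a unipotent family of motives over $S$. There is a constant $c$
  such that, for all $x\in S(\ov k)$,
  \[
    |h(M_{x})-h_{\cL}(x)|\le c\log h_{A}(x).
  \]
\end{theorem}
\begin{proof}
  We compute $h_{\cL}$ with the model
  $\bigotimes_{r}(\det\cG^{r})^{\otimes r}$ and with smooth metrics
  $\|\cdot\|_{0}$. By Theorem \ref{thm:lattices} and Lemma
  \ref{lem:sandwich}, the finite places contribute to
  $h(M_{x})-h_{\cL}(x)$ at most $\log N\sum_{r}r\operatorname{rk}\cG^{r}$ in
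  absolute value.

  At a complex place of $k$, choose a polarization of the variation of Hodge
  structure. The Hodge norm of an integral generator of its determinant is
  locally constant. Hence the metric of Section \ref{sec:def} is a locally
  constant multiple of the Hodge metric of $\cL$. The Hodge norms of local
  sections of $\cE$ and of its dual grow at most like powers of logarithms
  along $D$ \cite[Thm.~5.21]{CKS}. Let $\lambda\ge0$ be an archimedean Weil
  function for $D$. Since the filtration of $\cE$ is by subbundles, we deduce
  that
  \[
    \bigl|\log(\|\cdot\|/\|\cdot\|_{0})\bigr|\le c_{1}\log(2+\lambda).
  \]
  The mean of $\lambda$ over the complex conjugates of $x$ is at most
  $h_{D}(x)+O(1)$, and hence at most $c_{2}h_{A}(x)$. By the concavity of the
  logarithm, the infinite places contribute at most
  $c_{1}\log(2+c_{2}h_{A}(x))$.
\end{proof}

\begin{remark}
  The first paragraph of the proof shows that $h(M_{x})$ agrees up to $O(1)$
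  with the height defined by a model of $\cL$ and by the singular Hodge
  metric.
\end{remark}

\section{The Northcott property}
\label{sec:northcott}

In this section $\bM$ is an arbitrary family of motives over $S$. We fix an
embedding $\ov k\subset\CC$. We say that the period map \emph{contracts} an
irreducible curve of $S_{\CC}$ if the Hodge filtration is flat along it.

We will use two facts from Hodge theory. The first is the theorem of Bakker,
Brunebarbe and Tsimerman \cite[Thm.~1.1]{BBT}: a period map is the composition
of a dominant algebraic morphism and a closed analytic immersion. The second
goes back to Griffiths: if a unipotent family has a generically immersive
period map, then $\cL$ is big on $\ov S$; see \cite[\S 6]{BBT}.

We say that $\bM$ has \emph{level three} if its \'etale lattice is constant
modulo $3$. This can always be arranged by a finite \'etale cover of $S$. A
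quasi-unipotent integral matrix that is congruent to the identity modulo $3$
is unipotent. Therefore the restriction of a family of level three to a smooth
subvariety is unipotent, and its monodromy is trivial as soon as it is finite.

For two real functions on the same set, we write $u\asymp v$ if there is $c>0$
with $u\le cv+c$ and $v\le cu+c$ after adding suitable constants to $u$ and
$v$. The Weil height on a projective space is denoted by $h$.

\begin{proposition}\label{prop:strata}
  Assume that $\bM$ has level three. After a finite extension of $k$, the
  scheme $S$ is a finite union of smooth locally closed subvarieties $U$, each
  with a morphism $q\colon U\to\PP^{m}$ that has the following properties.
  \begin{enumerate}[(i)]
  \item The non-empty fibres of $q$ are smooth and geometrically connected,
    and the Hodge filtration is flat along them.
  \item If $K/k$ is finite and $x,y\in U(K)$ satisfy $q(x)=q(y)$, then
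    $M_{x}\cong M_{y}$ over $K$.
  \item On $U(\ov k)$ we have $h(M_{x})\asymp h(q(x))$.
  \end{enumerate}
  Moreover, if a morphism $\pi\colon S\to\PP^{n}$ contracts exactly the same
  curves as the period map, then $h(M_{x})\asymp h(\pi(x))$ on $S(\ov k)$.
\end{proposition}
\begin{proof}
  By noetherian induction, we may assume that $S$ is smooth and geometrically
  irreducible, and it suffices to prove all the assertions on a dense open
  subset $U$. We may also assume that the Kodaira--Spencer map
  \[
    \kappa\colon T_{S}\longrightarrow\bigoplus_{r}\Hom(\gr^{r},\gr^{r-1})
  \]
  has constant rank $\rho$. This map is defined over $k$, and it is the
  differential of the period map.

  Since the period map is algebraic, there are $\rho$ rational functions on
  $S_{\CC}$ whose differentials are generically independent and vanish on
  $\ker\kappa$. They are defined over a finitely generated $\ov k$-algebra.
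  Specializing at a general closed point, we obtain such functions over
  $\ov k$, and hence, after an extension, over $k$. Let $B\subset\PP^{m}$ be a
  variety whose function field is the algebraic closure in $k(S)$ of the field
  that they generate. After shrinking, we get a smooth surjective morphism
  $q\colon U\to B$ with geometrically connected fibres and
  $\ker dq=\ker\kappa$. This gives (i).

  Let $x,y$ be as in (ii) and let $F$ be the fibre that contains them. At
  every complex embedding, the Hodge metric is flat along $F$. So the
  monodromy of $\bM|_{F}$ is finite, and hence trivial. Let $W$ be a smooth
  projective compactification of $X|_{F}$ over $K$. Restriction, followed by
  $e$, defines morphisms of rational realizations
  \[
    M_{x}\otimes\QQ\longleftarrow H^{w}(W)\otimes\QQ\longrightarrow
    M_{y}\otimes\QQ .
  \]
  They are surjective by the theorem of the fixed part
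  \cite[Thm.~4.1.1]{De}. On Betti realizations they correspond under parallel
  transport, so they have the same kernel. The induced isomorphism
  $M_{x}\otimes\QQ\cong M_{y}\otimes\QQ$ is parallel transport, and thus it
  preserves the lattices. This proves (ii).

  Shrinking $B$, we find a smooth irreducible subvariety $Z\subset U$ that is
  finite \'etale over $B$. By (ii), it suffices to prove (iii) on $Z$. This is
  trivial if $\rho=0$, so let $\rho>0$. Choose a normal crossings
  compactification $\ov Z$ to which $q$ extends. The period map is immersive
  on $Z$, so $\cL$ is big on $\ov Z$. The bundle $q^{*}\OO(1)$ is big as well.
  If $L$ is big and $A$ is ample, then $nL-A$ and $nA-L$ are effective for
  some $n$. Hence $h_{L}\asymp h_{A}$ outside a divisor. Applying this to both
  bundles and using Theorem \ref{thm:heights}, we obtain
  \[
    h(M_{z})\asymp h_{A}(z)\asymp h(q(z))
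  \]
  on a dense open subset of $Z$. Shrinking $B$ once more gives (iii).

  Finally, a morphism $\pi$ as in the statement is constant on the fibres of
  $q$ and contracts no curve of $Z$. We choose $\ov Z$ so that $\pi$ also
  extends. Then $\pi^{*}\OO(1)$ is big, and the same argument applies.
\end{proof}

If a motive has semistable reduction everywhere, then the inertia groups at
the places not dividing $\ell$ act unipotently on its $\ell$-adic realization.
This is the only consequence of semistability that the next proof uses.

\begin{theorem}\label{thm:northcott}
  Let $\bM$ be any family of motives over $S$, and let $b$ and $d$ be real
  numbers.
  \begin{enumerate}[(i)]
  \item The function $h(M_{x})$ is bounded below on $S(\ov k)$.
  \item The motives $M_{x}$ with $[k(x):k]\le d$ and $h(M_{x})\le b$ fall into
    finitely many isomorphism classes over $\ov k$. If the period map
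    contracts no curve, there are only finitely many such points $x$.
  \item Let $K/k$ be finite. The motives $M_{x}$, $x\in S(K)$, that have
    semistable reduction everywhere and satisfy $h(M_{x})\le b$ fall into
    finitely many isomorphism classes over $K$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Let $S'\to S$ be the finite \'etale cover that parametrizes the bases of the
  \'etale lattice modulo $3$. We apply Proposition \ref{prop:strata} to $S'$.
  This gives (i) at once. The lifts $x'$ of the points considered in (ii) have
  bounded degree, and $h(q(x'))$ is bounded. By Northcott's theorem they lie
  in finitely many fibres of the maps $q$. On each fibre the motive is
  constant. If the period map contracts no curve, each fibre is a point. This
  proves (ii).

  Let $\Sigma$ be the set of points considered in (iii). By (ii), there is a
  finite set of places of $K$ outside which, for every $x\in\Sigma$, inertia
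  acts on the $3$-adic realization of $M_{x}$ through a finite group. The
  action is also unipotent, so it is trivial. Thus the lifts $x'$ are defined
  over extensions of $K$ of bounded degree that are unramified outside a fixed
  finite set. By Hermite's theorem, they are all defined over one finite
  Galois extension $K'/K$. We may assume that the strata $U$ and the maps $q$
  are defined over $K'$. By Proposition \ref{prop:strata}(ii), the motives
  $M_{x}$, $x\in\Sigma$, fall into finitely many classes over $K'$.

  It remains to see that a motive $M$ over $K$ has finitely many forms that
  become isomorphic to it over $K'$. Their classes inject into
  $H^{1}(\Gal(K'/K),\Aut(M_{K'}))$. The group $\Aut(M_{K'})$ is the unit group
  of an order in a finite dimensional $\QQ$-algebra, on which the Galois group
  acts by algebra automorphisms. This cohomology set is therefore finite, by
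  the theorem of Borel and Serre on arithmetic groups \cite[Prop.~3.8]{BS}.
\end{proof}

\section{Complete intersections, surfaces and isogeny classes}

Theorem \ref{thm:northcott} proves Kato's conjecture for every class of
varieties that becomes bounded once the Hodge numbers are fixed. We give two
instances.

\begin{corollary}\label{cor:classes}
  Fix a number field $K$, an integer $n\ge1$, Hodge numbers of weight $n$, and
  a real number $b$. Let $Y$ run over all smooth complete intersections of
  dimension $n$ in projective spaces over $K$ and, if $n=2$, also over all
  smooth projective surfaces of general type over $K$. The motives $H^{n}(Y)$
  that have the given Hodge numbers, semistable reduction everywhere and
  height at most $b$ fall into finitely many isomorphism classes over $K$.
\end{corollary}
\begin{proof}
  By Theorem \ref{thm:northcott}(iii), applied to finitely many Hilbert
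  schemes, it suffices to embed these varieties over $K$ with bounded degree
  in a projective space of bounded dimension. For a complete intersection with
  degrees $d_{i}\ge2$, the canonical bundle is $\OO(\sum(d_{i}-1)-n-1)$. Hence
  $\sum(d_{i}-1)\le h^{n,0}+n$, and there are finitely many multidegrees.

  Let $Y$ be a surface of general type. Let $H$ be the pull-back of the very
  ample class $5K_{Y_{\mathrm{can}}}$ from its canonical model. By the
  Bogomolov--Miyaoka--Yau inequality, $H^{2}$ and $H\cdot K_{Y}$ are bounded
  in terms of $h^{2,0}$. The geometric curves $E_{i}$ with $H\cdot E_{i}=0$
  are smooth and rational. Their number and their self-intersections are
  bounded in terms of the second Betti number, and their intersection matrix
  is negative definite. So there is a unique rational combination $E$ of them
  with $E\cdot E_{i}=-1$ for all $i$. It is Galois invariant, and its
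  coefficients belong to a fixed finite set.

  Any other irreducible curve $\Gamma$ satisfies
  $0\le E_{i}\cdot\Gamma\le H\cdot\Gamma$. This is seen by taking a hyperplane
  through the image of $E_{i}$ that does not contain the image of $\Gamma$. By
  Nakai's criterion, $mH-E$ is ample for a bounded $m$. Clearing denominators,
  we obtain an ample divisor $L$ over $K$ with $L^{2}$ and $L\cdot K_{Y}$
  bounded. By Reider's theorem, $K_{Y}+4L$ is very ample, and it gives the
  required embedding.
\end{proof}

Fix $n\ge1$ and $d\ge3$. Choose a projective embedding, over $\QQ$, of the GIT
quotient of the space of hypersurfaces of degree $d$ in $\PP^{n+1}$. For a
smooth hypersurface $Y$ over $\ov\QQ$, let $h_{\mathrm{GIT}}(Y)$ be the Weil
height of its image in this quotient.

\begin{corollary}\label{cor:git}
  Assume that $(n,d)\ne(2,3)$. Then $h(H^{n}(Y))\asymp h_{\mathrm{GIT}}(Y)$ on
  the set of all smooth hypersurfaces of degree $d$ in $\PP^{n+1}$ over
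  $\ov\QQ$. In particular, up to projective equivalence over $\ov\QQ$, only
  finitely many of them are defined over fields of bounded degree and have a
  motive of bounded height.
\end{corollary}
\begin{proof}
  By the infinitesimal Torelli theorem \cite{Gr}, a curve in the space of
  smooth hypersurfaces is contracted by the period map if and only if it lies
  in an orbit of the projective group. Smooth hypersurfaces are stable, so
  these are also the curves contracted by the quotient map. We pass to level
  three and apply the last assertion of Proposition \ref{prop:strata}.
\end{proof}

We end with the counterpart of the last step of Faltings' argument.

\begin{corollary}\label{cor:isogeny}
  Let $X\to S$ be a smooth projective family over a number field $K$, whose
  period map in degree $w$ contracts no curve.
  \begin{enumerate}[(i)]
  \item For each $x\in S(K)$, there are only finitely many $y\in S(K)$ such
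    that $H^{w}(X_{y})$ is isogenous to $H^{w}(X_{x})$ over $K$.
  \item Suppose that the family extends to a smooth projective family over a
    separated scheme $\mathcal S$ of finite type over $R=\OO_{K}[1/N]$. Assume
    that, for some prime $\ell$ and all $x,y\in\mathcal S(R)$, the Galois
    representation $H^{w}(X_{x,\ov K},\QQ_{\ell})$ is semisimple and the Tate
    conjecture holds for $X_{x}\times X_{y}$. Then $\mathcal S(R)$ is finite.
  \end{enumerate}
\end{corollary}
\begin{proof}
  To prove (i), extend $K$ so that $H^{w}(X_{x})$ has semistable reduction
  everywhere. An isogeny identifies $H^{w}(X_{y})$ with $H^{w}(X_{x})$ endowed
  with another Galois stable lattice. By \cite[Thm.~1.1]{Kos}, the heights of
  these motives form a finite set. We conclude by Theorem
  \ref{thm:northcott}(ii).

  The representations in (ii) are semisimple, of bounded dimension and
  unramified outside $N\ell$. Their Frobenius traces are integers that satisfy
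  the Weil bounds. By Faltings' finiteness lemma \cite[\S 6]{Fa}, they fall
  into finitely many isomorphism classes. If those attached to $x$ and $y$ are
  isomorphic, the Tate conjecture shows that some $\QQ_{\ell}$-linear
  combination of correspondences induces an isomorphism between them. By
  density, so does a rational combination, and a multiple of it is an isogeny.
  Now (i) applies.
\end{proof}

\end{document}
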